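\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Pol}{\mathscr{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Free transport and the classification of reduced free product $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the simple non-nuclear $C^*$-algebras built from finite dimensional ones by tracial reduced free products, amalgamated free products and HNN extensions over finite dimensional subalgebras are classified by their $K$-theory and trace. This solves the isomorphism problem for the reduced $C^*$-algebras of $C^*$-simple virtually free groups, and for the Guionnet--Jones--Shlyakhtenko $C^*$-algebras of subfactor planar algebras of any depth. For example, $C^*_r(PSL_2(\Z))\cong C^*_r(\Z/2* S_3)$. The isomorphisms come from free transport along one edge of a weighted graph. The same transport yields a locally free group which is not free and has the same reduced $C^*$-algebra as $\F_2$. Thus non-abelian free groups are not $C^*$-superrigid.
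\end{abstract}

\maketitle

\section{Introduction}

Reduced free products of finite dimensional $C^*$-algebras are among the oldest examples of simple $C^*$-algebras that are not nuclear. Their amalgamated and HNN versions include the reduced $C^*$-algebras of virtually free groups, and they are close relatives of the $C^*$-algebras associated to subfactor planar algebras in \cite{GJS11} and \cite{HP14}. Much is known about their simplicity \cite{A82}, \cite{D99}, stable rank \cite{DHR97}, and $K$-theory \cite{FG20}, \cite{H19}. The isomorphism problem asks when two of them are isomorphic. $K$-theory tells some of them apart, but the general classification theorems that would give a converse require nuclearity. To our knowledge the problem has remained open even for free products of two finite groups.

The corresponding problem for von Neumann algebras was recently solved by OpenAI \cite{O26}, who proved that the free group factors are all isomorphic. Shlyakhtenko \cite{S26} adapted the argument to show that the $C^*$-algebra of a free semicircular $n$-tuple does not depend on $n\in\{2,3,\ldots,\infty\}$, and that reduced free group $C^*$-algebras have free absorption properties. The first classification results for reduced free products are due to Hirshberg and Phillips and to Elliott, Li, and Niu. For these we rely on the account of Nawata \cite{Na26}, who treats tensor products of free group $C^*$-algebras with the Razak--Jacelon algebra.

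Our weighted graph setting is close to that of Nelson \cite{N14}. He observed that the free transport of Guionnet and Shlyakhtenko \cite{GS14} can be encoded by planar tangles, with variables on the edges of a weighted graph, where it is governed by a Schwinger--Dyson equation. It then converges in operator norm and acts on the algebras of loops. He used this to change the trace while keeping the graph. In this paper we use a different transport on the edges to change the graph. We allow unitary edges between sums of vertices as well as Gaussian edges, so that all of the algebras mentioned above are corners of graph algebras.

The main result, Theorem \ref{classification}, says that two simple non-nuclear algebras of this kind are isomorphic if and only if they have the same invariant $(K_0,[1],\tau_*,K_1)$. There are three steps. We first rearrange the graph until one edge has diffuse algebras at both ends. Transport along this edge then shows that infinitely many Gaussian edges can be added without changing the algebra. Once they are present, every change of presentation of the abelian group $K_0$ can be carried out on the algebra itself. As a consequence, the reduced $C^*$-algebra of a non-amenable free product of finitely many finite groups is determined by two integers (Corollary \ref{groups}).

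A group $G$ is \emph{$C^*$-superrigid} if $C^*_r(G)\cong C^*_r(H)$ implies $G\cong H$. It is a well-known problem whether all torsion-free groups, and in particular the free groups, have this property (\emph{cf.} \cite{CI18} and \cite{ER18}). A second application of the transport, Theorem \ref{superrigid}, answers both questions negatively.

The mechanism of Section \ref{transport} is that of \cite{O26}: a trace-preserving flow, designed with Fox calculus and the free Poisson law, moves the generators very little and a long word a great deal. Its use for $C^*$-algebras, through approximation by automorphisms, is due to \cite{S26}. We need it for an edge which need not split the algebra as a free product, and we prove it in that form without assuming the results of either paper. Our unitary edges are modeled on Bergman's universal ring constructions \cite{B74} and the separated graphs of Ara and Goodearl \cite{AG11}.

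\section{Weighted Graphs}

A \emph{tracial algebra} is a separable $C^*$-algebra $B$ with an approximate unit of projections and a faithful lower semicontinuous trace $\tau$ which is finite on projections. Traces need not be normalized, and inclusions and isomorphisms of tracial algebras preserve them. A \emph{projection over $B$} is a non-zero projection $p$ in some $M_k(B)$, and $pBp$ means $pM_k(B)p$. Laws and freeness in $pBp$ refer to $\tau/\tau(p)$. We write $B\sim B'$ for trace-preserving Morita equivalence.

Free products of $C^*$-algebras are reduced. We let $\Sc=C^*(S_1,S_2,\ldots)$ be generated by an infinite free family of standard semicircular elements. We will use the following results of \cite{A82} and \cite{DHR97}.

\begin{prop}\label{sr1}
If $B_1$ and $B_2$ are unital, carry faithful tracial states, and contain Haar unitaries, then $B_1*B_2$ is simple, has a unique tracial state, and has stable rank one.
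\end{prop}

Stable rank one implies cancellation of projections. It also implies that a unitary with trivial $K_1$-class is a product of exponentials \cite{R87}.

\subsection{Free edges}

Let $p,q$ be projections over $B$. An \emph{edge} $y\colon p\to q$ is a matrix $y=qyp$ with entries in a tracial algebra containing $B$. The $C^*$-algebra generated by $B$ and these entries is denoted $B\gen{y}$.

\begin{defi}
The following edges are called \emph{free over $B$}.
\begin{enumerate}
\item A \emph{unitary edge} $u$ satisfies $u^*u=p$, $uu^*=q$, and $\tau(b_0u^{\epsilon_1}b_1\cdots u^{\epsilon_n}b_n)=0$ for every reduced word with $n\geq1$. Here $\epsilon_i=\pm1$, $u^{-1}=u^*$, and the $b_i$ are matrices over $B$. The word is \emph{reduced} if $\tau(pb_i)=0$ whenever $(\epsilon_i,\epsilon_{i+1})=(1,-1)$ and $\tau(qb_i)=0$ whenever $(\epsilon_i,\epsilon_{i+1})=(-1,1)$.
\item When $\tau(p)<\tau(q)$, an \emph{isometric edge} is the restriction to $p$ of a free unitary edge $p\oplus r\to q$ over $B\oplus\C r$, where $\tau(r)=\tau(q)-\tau(p)$.
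\item A \emph{semicircular loop} at $p$ is a centered semicircular element of the corner $p$ which is free from $pBp$. A \emph{circular edge} $p\to q$ is the off-diagonal block of a semicircular loop at $p\oplus q$. These two kinds of edge are called \emph{Gaussian}. Their variances play no role.
\end{enumerate}
A countable family of edges between projections over $B$ is \emph{free} if each member is free over the algebra generated by $B$ and the other members.
\end{defi}

If $B$ is unital and $p,q\in B$ are orthogonal, then
\begin{equation}\label{amalgam}
B\gen{y}=B*_C C^*(C,y),\qquad C=\operatorname{span}\{1,p,q\},
\end{equation}
and likewise for a semicircular loop, with $C=\operatorname{span}\{1,p\}$. Passing to matrices, corners, and inductive limits shows that free families always exist. The algebra they generate is unique and does not depend on the order in which the edges are adjoined. A family of unitary edges is free exactly when $\tau$ vanishes on reduced words, where now a centering condition is imposed only between an edge and its own adjoint. From here on, all adjoined edges are free.

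The next lemma collects standard rules for working with such edges.

\begin{lem}\label{rules}
\begin{enumerate}
\item[(a)] A free edge stays free when its ends are replaced by equivalent projections using partial isometries over $B$. For a semicircular loop one uses the same partial isometry at both ends.
\item[(b)] The blocks of a Gaussian edge with respect to decompositions of its ends over $B$ form a free Gaussian family, up to the symmetry of a self-adjoint matrix. A circular edge $p\to p$ amounts to two semicircular loops.
\item[(c)] If $y\colon p\to q$ is circular and $\tau(p)\leq\tau(q)$, then $|y|$ has an atomless law supported on an interval. If $\tau(p)<\tau(q)$, this interval avoids $0$, and the polar decomposition gives $B\gen{y}=B\gen{v,s}$ with $v\colon p\to q$ an isometric edge and $s$ a semicircular loop at $p$.
\item[(d)] If $u\colon p_1\oplus p_2\to q$ is a unitary edge, then $v=up_1$ is an isometric edge, $vv^*$ is free from $qBq$, and $up_2\colon p_2\to q-vv^*$ is a free unitary edge over $B\gen{v}$.
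\item[(e)] In a corner $q$, let a non-zero projection $f$ be free from a self-adjoint $h$. Then $\lambda$ is an atom of $fhf$ in the corner $f$ if and only if $\tau(f)+\tau(1_{\{\lambda\}}(h))>\tau(q)$. If $f$ and $h$ are both projections other than $0$ and $q$, the law of $fhf$ consists of a non-zero density on an interval and at most two isolated atoms, at $0$ and $1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the definitions. Parts (b) and (c) are the large $N$ limits of the corresponding facts for Gaussian matrices (\emph{cf.} \cite{VDN92}, \cite{D93}, and \cite{BG09}). They concern only the finite dimensional algebra generated by the ends, and pass to $B$ by (\ref{amalgam}). For (d), adjoin a unitary edge $z\colon r\to p_2$. By (a), $u(p_1\oplus z)$ is a free unitary edge. Taking $r$ to be a new summand shows that $v$ is isometric. Taking $r=p_2$ shows that $u(p_1\oplus z)$ has the same law over $B$ as $u$, while its second component is free over $B\gen{u}$. The freeness of $vv^*$ from $qBq$ is read off from reduced words. For (e), see \cite{BB04} and \cite{VDN92}.
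\end{proof}

We call the operation in (d) \emph{revealing} $up_1$. A projection $e$ over $B$ is \emph{diffuse} if $eBe$ contains a self-adjoint element with atomless law. The distribution function of this element is continuous, so $eBe$ then contains a Haar unitary and a standard semicircular element.

\subsection{The $C^*$-algebra of a weighted graph}

\begin{defi}
A \emph{weighted graph} $\Gamma$ consists of a countable set $V$ of vertices with weights $\mu\colon V\to(0,\infty)$, and countably many edges of the following kinds. There are circular edges between distinct vertices, and semicircular loops. There is also a set $E$ of unitary edges $j\colon s(j)\to t(j)$, whose ends are non-empty finite sums of vertices, with repetitions allowed, such that $\mu(s(j))=\mu(t(j))$.

We let $\A(\Gamma)$ be the result of adjoining these edges freely to $c_0(V)$, with the trace given by $\mu$. A unital $C^*$-algebra is \emph{freely presented} if it is isomorphic to $p\A(\Gamma)p$ for a full projection $p$ over some $\A(\Gamma)$.
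\end{defi}

Suppose one end of a unitary edge is a single vertex $r$ and the other end is $P\neq r$. We may then \emph{eliminate} $r$: delete $r$ and this edge, replace $r$ by $P$ in all other edges, and split the Gaussian edges into blocks. By Lemma \ref{rules}(a) and (b), the new algebra is a full corner of the old one.

\begin{ex}\label{graph_of_algebras}
Consider a countable connected graph of finite dimensional $C^*$-algebras, with vertex algebras $B_v$, edge algebras $C_j$, and compatible faithful tracial states. Its reduced fundamental algebra \cite{FF14} is freely presented. This covers reduced free products, amalgamated free products, and HNN extensions. It also covers $C^*_r(G)$ for the fundamental group $G$ of a graph of finite groups, and so for every finitely generated virtually free group.

Indeed, the fundamental algebra is a full corner of the algebra generated by $\bigoplus B_v$ and partial isometries $t_j$ intertwining the two copies of $C_j$, with the trace vanishing on words that are reduced over the $C_j$. Choose a minimal projection $f$ in each simple summand of $C_j$. The elements $t_jf$ recover $t_j$. They form a free family of unitary edges, since the expectation of $fbf'$ onto $C_j$ vanishes if $f\neq f'$ or $\tau(fbf')=0$. Finally, $\bigoplus B_v\sim c_0(V)$, where $V$ is the set of its simple summands.
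\end{ex}

\begin{ex}\label{GJS}
Let $\mathcal{P}$ be a subfactor planar algebra with loop parameter $\delta>1$. Let $\Gamma$ be its principal graph, with circular edges and with the dimension function as weights, so that $\mu(\star)=1$. The $C^*$-completion $A(\mathcal{P})$ of the Guionnet--Jones--Shlyakhtenko algebra $Gr_0^+\mathcal{P}$ is the corner of $\A(\Gamma)$ at $\star$. The algebra $\A(\Gamma)$ is simple and non-nuclear (\emph{cf.} \cite{GJS11} and \cite{HP14}).
\end{ex}

Write $\Z V$ and $\Z E$ for the free abelian groups on $V$ and $E$, and define $d\colon\Z E\to\Z V$ by $d(j)=t(j)-s(j)$.

\begin{prop}\label{K-theory}
The classes of the vertices identify $K_0(\A(\Gamma))$ with $\Z V/d(\Z E)$. The group $K_1(\A(\Gamma))$ is free abelian of the same rank as $\ker d$.
\end{prop}
\begin{proof}
By \cite{FG20} or \cite{H19}, a reduced amalgamated free product $B_1*_CB_2$ with faithful expectations has a six-term exact sequence with maps $K_*(C)\to K_*(B_1)\oplus K_*(B_2)\to K_*(B_1*_CB_2)$. We apply this to (\ref{amalgam}).

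For a Gaussian edge, $C\subset C^*(C,y)$ is an isomorphism on $K$-theory. For a loop or for ends of equal trace this follows by contracting $y$ to $0$. Otherwise $C^*(C,y)$ is the sum of $M_2(C[a,b])$ and one or two copies of $\C$, and one checks it directly. So Gaussian edges do not change $K$-theory. For a unitary edge $u\colon p\to q$ we obtain
\[
0\to K_1(B)\to K_1(B\gen{u})\to\Z\xrightarrow{[q]-[p]}K_0(B)\to K_0(B\gen{u})\to0.
\]
Thus each unitary edge imposes its relation on $K_0$. It adds a summand $\Z$ to $K_1$ exactly when it raises the rank of $\ker d$. The result follows by induction and continuity of $K$-theory.
\end{proof}

\subsection{An edge with diffuse ends}

\begin{prop}\label{good_edge}
Suppose $\A(\Gamma_0)$ is not of type $\mathrm{I}$ for some finite subgraph $\Gamma_0\subset\Gamma$, as happens whenever $\A(\Gamma)$ is not nuclear. Then $\A(\Gamma)\sim B\gen{u}$ for a tracial algebra $B$ and a free unitary edge $u$ between two diffuse projections over $B$.
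\end{prop}
\begin{proof}
It suffices to find $u\colon P\to Q$ such that $P$ and $Q$ have diffuse subprojections $e$ and $e'$. To see this, assume by symmetry that $\tau(e)\leq\tau(e')$. If $e=P$ then $e'=Q$ and we are done. Otherwise reveal $u(P-e)$. The remaining edge goes from $e$ to $f=ueu^*$, which is free from $QBQ$. Take $h\in e'Be'$ positive and invertible with atomless law. Its only possible atom in $QBQ$ is $0$, of mass $\tau(Q)-\tau(e')$. Hence $fhf$ is atomless by Lemma \ref{rules}(e), and $f$ is diffuse.

Now eliminate vertices using edges of $\Gamma_0$, making the same substitutions in $\Gamma$, for as long as possible. This stops because $\Gamma_0$ is finite. Each unitary edge of $\Gamma_0$ is then either a loop at a single vertex or has at least two summands at each end. Replace $\Gamma_0$ by a connected component whose algebra is not of type I.

An \emph{attachment} at a vertex $p$ is a loop at $p$, or an occurrence of $p$ in an end of an edge which is not a loop. Each attachment provides a diffuse subprojection of $p$ using only the edge concerned. This is clear for a loop, and it follows from Lemma \ref{rules}(c) for a circular edge. If $p$ is a summand of $P$ and $w\colon P\to Q$ is unitary, choose a proper summand $q$ of $Q$. Then $p$ and $w^*qw$ are free non-trivial projections in the corner $P$. By Lemma \ref{rules}(e), the continuous part of $pw^*qwp$ is supported on a spectral projection which lies in the $C^*$-algebra.

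Suppose some vertex $p$ has two attachments in $\Gamma_0$. Add a vertex $p'$ of the same weight and a unitary edge $u\colon p'\to p$, and move one attachment from $p$ to $p'$. Eliminating $p'$ recovers $\Gamma$. If $B$ is the algebra of the new graph without $u$, then both $p$ and $p'$ have diffuse subprojections in $B$, as required.

Otherwise $\Gamma_0$ has at most one edge, and no vertex is repeated unless that edge is a loop. A point, a loop, and a circular edge give algebras of type I. So does a unitary edge with two summands at each end, since its algebra is Morita equivalent to one generated by two projections. Grouping summands and taking an adjoint if necessary, we are left with
\[
u\colon P=p\oplus p'\longrightarrow q_1\oplus q_2\oplus q_3,\qquad \tau(q_1)<\tau(P)/2\leq\tau(p).
\]
Reveal $u^*q_1$. The projection $f=P-u^*q_1u$ is free from $p$, and $\tau(f)+\tau(p)>\tau(P)$. By Lemma \ref{rules}(e), $fpf$ has both an atom and a continuous part, so $f$ has a proper diffuse subprojection $e$. Next reveal $u(f-e)$. Then $f'=ueu^*$ is a non-trivial projection in the corner $q_2\oplus q_3$ which is free from $q_2$, so $f'$ has a diffuse subprojection. The remaining edge $e\to f'$ is the one we want.
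\end{proof}

\section{Free Transport}\label{transport}

In this section $B$ is a unital tracial algebra whose unit is the sum of two diffuse projections $e,e'$ of trace one, and $u\colon e'\to e$ is a free unitary edge. We set
\[
M=eB\gen{u}e
\]
and write $1$ for its unit. If $B=B_1\oplus B_2$ with $e$ the unit of $B_1$, then $M=B_1*B_2$. In general $eBe'$ need not vanish.

Fix Haar unitaries $b\in eBe$ and $c_0\in e'Be'$, and put $c=uc_0u^*$. Then $b$ and $c$ generate a free group $F$, on which $\tau$ is the canonical trace.

\subsection{The differential operators}

Let $\Pol$ be the corner at $e$ of the universal $*$-algebra generated by $B$ and $u$ subject to $u^*u=e'$ and $uu^*=e$. We evaluate traces and norms of its elements in $M$. On algebraic tensors we use the notation
\[
x(a\otimes a')y=xa\otimes a'y,\quad (x\otimes y)\#a=xay,\quad (x\otimes y)\#(a\otimes a')=xa\otimes a'y,\quad (x\otimes y)^\dagger=y^*\otimes x^*.
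\]
A derivation $\partial\colon\Pol\to\Pol\otimes\Pol$ is \emph{real} if $\partial(x^*)=(\partial x)^\dagger$. For $\xi\in\Pol\otimes\Pol$, the formula $\partial^\xi x=\partial x\#\xi$ defines another derivation. It is real if $\partial$ is real and $\xi=\xi^\dagger$.

Our basic real derivation is given by
\[
\partial_0B=0,\qquad \partial_0u=i\,e\otimes u,\qquad \partial_0u^*=-i\,u^*\otimes e.
\]
For $\lambda\in\R F$ put $\hat\lambda=\sum_g\lambda(g)\,g\otimes g^{-1}$. Let $D\colon F\to\Z F$ be the cocycle determined by
\[
D(gh)=D(g)+gD(h),\qquad D(b)=0,\qquad D(c)=1-c.
\]
Checking on the generators gives $\partial_0g=i\widehat{D(g)}\,g$ for $g\in F$. For $\kappa\in\R F$, the real derivation $\partial_\kappa:=\partial_0^{\hat\kappa}$ therefore satisfies
\begin{equation}\label{on_group}
\partial_\kappa g=i\,\widehat{D(g)\kappa}\;g,\qquad g\in F.
\end{equation}

For $\xi=\sum_jx_j\otimes y_j$ define
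\[
\|\xi\|_*=\max\Big\{\Big\|\sum_{j,k}\tau(x_j^*x_k)\,y_j^*y_k\Big\|,\ \Big\|\sum_{j,k}\tau(y_jy_k^*)\,x_jx_k^*\Big\|\Big\}^{1/2}.
\]

\begin{lem}\label{norms}
If $x,y\in M$ are contractions, then $\|x\xi y\|_*$, $\|\xi\#(x\otimes y)\|_*$, $\|(\tau\otimes\id)\xi\|$, and $\|(\id\otimes\tau)\xi\|$ are all at most $\|\xi\|_*$. Also $\|\hat\lambda\|_*=\|\lambda\|_2$. If $N$ is a unital $C^*$-algebra with a faithful tracial state and $a\in N$ has trace zero, then in $M*N$
\[
\|\xi\#a\|\leq2\|a\|\,\|\xi\|_*.
\]
\end{lem}
\begin{proof}
The first assertions hold because $\|\cdot\|_*$ is the larger of the Hilbert module norms of $L^2(M)\otimes M$ and $M\otimes L^2(M)$. For the last, let $\Pi$ be the projection of $L^2(M*N)$ onto the closed span of $1$ and the reduced words beginning with a letter from $N$. Then $\Pi x\Pi=\tau(x)\Pi$ for $x\in M$, and $a=\Pi a+(1-\Pi)a\Pi$. Writing $\xi$ with the $x_j$ orthonormal in $L^2(M)$, we get
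\[
\Big\|\sum x_j\Pi ay_j\Big\|^2=\Big\|\sum y_j^*a^*\Pi ay_j\Big\|\leq\|a\|^2\|\xi\|_*^2.
\]
The term containing $(1-\Pi)a\Pi$ is bounded in the same way after taking adjoints.
\end{proof}

\subsection{The Schwinger--Dyson equation}

We say that $J\in\Pol$ is \emph{conjugate} to $\partial$ if
\begin{equation}\label{SD}
\tau\otimes\tau(\partial x)=\tau(Jx),\qquad x\in\Pol.
\end{equation}
If $\partial$ is real, we may and do take $J=J^*$. Applying (\ref{SD}) to $axa'$ gives Voiculescu's formula \cite{V98}: the derivation $\partial^{a\otimes a'}$ has the conjugate variable
\begin{equation}\label{conjugate}
a'Ja-a'(\tau\otimes\id)(\partial a)-(\id\otimes\tau)(\partial a')\,a.
\end{equation}

\begin{lem}\label{zero}
For every $\kappa\in\R F$, zero is conjugate to $\partial_\kappa$.
\end{lem}
\begin{proof}
The algebra $\Pol$ is spanned by $eBe$ and reduced words. In each term of $\partial_0$ applied to a reduced word, one tensor factor is a reduced word containing $u$ or $u^*$. So zero is conjugate to $\partial_0$. For $a\otimes a'=g\otimes g^{-1}$, formula (\ref{conjugate}) gives the scalar $-iD(g)(1)-iD(g^{-1})(g^{-1})$. It vanishes because $D(g^{-1})=-g^{-1}D(g)$.
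\end{proof}

The next lemma turns solutions of (\ref{SD}) into flows. The exponentiation argument is from \cite{V02}, and case (2) is of the kind considered in \cite{S09}.

\begin{lem}\label{flow}
Let $\partial=\partial_0^\xi$ with $\xi=\xi^\dagger$, and let $J$ be conjugate to $\partial$. Define a $*$-derivation $\Theta$ of the algebraic free product of $\Pol$ and $N_0$ in one of the following two ways.
\begin{enumerate}
\item $J=0$, $N_0=N$ is a unital $C^*$-algebra with a faithful tracial state, $a=a^*\in N$ has trace zero, $\Theta x=\partial x\#a$ for $x\in\Pol$, and $\Theta N=0$.
\item $N_0=\C[S]$ and $N=C^*(S)$ for a standard semicircular element $S$, $\Theta x=\partial x\#S$ for $x\in\Pol$, and $\Theta S=-J$.
\end{enumerate}
Then there is a one-parameter group of trace-preserving automorphisms $\alpha_t$ of $M*N$ such that $\frac{d}{dt}\alpha_t(x)=\alpha_t(\Theta x)$ for all $x$ in the algebraic free product.
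\end{lem}
\begin{proof}
Extend $\partial$ by $\partial N_0=0$. Equation (\ref{SD}) remains true, since by freeness both sides vanish on every centered alternating word containing a letter from $N_0$.

We claim that $\tau\circ\Theta=0$. Put $a=S$ in case (2). Let $x$ be a word in $\Pol$ and $N_0$, written in case (2) with single letters $S$. Expand $\tau(\partial x\#a)$ in free cumulants, and sort the terms by the block containing the inserted letter $a$. As $\tau(a)=0$, this block also contains $r\geq1$ letters of $x$, all from $N_0$. These cut the cyclic word $x$ into arcs $y_1,\ldots,y_r$. Summing over insertions in the arc $y_k$ gives a fixed cumulant of order $r+1$ multiplied by
\[
\tau\otimes\tau(\partial y_k)\prod_{l\neq k}\tau(y_l)=\tau(Jy_k)\prod_{l\neq k}\tau(y_l).
\]
In case (1) this is zero. In case (2) only $r=1$ contributes. The total is then the sum of the traces of the words obtained from $x$ by replacing one letter $S$ by $J$, which cancels the contribution of $\Theta S=-J$. This proves the claim.

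Let the degree of a monomial be its number of letters $u$ and $u^*$, together with the letters $S$ in case (2). The derivation $\Theta$ replaces one such letter at a time by a fixed finite sum of monomials. So there are constants $C,l\geq 1$ such that for every monomial $x$ of degree $k$,
\[
\|\Theta^nx\|\leq C_x\,C^n\,k(k+l)\cdots(k+(n-1)l).
\]
Hence $\alpha_t(x)=\sum_nt^n\Theta^nx/n!$ converges absolutely for $|t|<1/(Cl)$, whatever the degree of $x$. It defines a trace-preserving $*$-homomorphism into $M*N$. Because the trace is faithful, it extends to an isometric endomorphism of $M*N$. Rearranging the series gives $\alpha_s\alpha_t=\alpha_{s+t}$ for small $s,t$. So these maps are automorphisms, and they extend to a one-parameter group.
\end{proof}

\subsection{Constructing the transport}

We first find a word which is very sensitive to the edge $u$.

\begin{lem}\label{long_word}
For every $\epsilon>0$ there are $w\in F$ and $\kappa\in\R F$ with $\|\kappa\|_2<\epsilon$ and $\|D(w)\kappa-1\|_2<\epsilon$.
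\end{lem}
\begin{proof}
For $m\geq2$ put $g_0=1$, $g_k=g_{k-1}cb^{m^k}$, and $w=g_m$. Then $D(w)=L(1-c)$, where $L=\sum_{k=0}^{m-1}g_k$. The moment $\tau((L^*L)^r)$ counts the solutions of
\begin{equation}\label{count}
g_{i_1}^{-1}g_{j_1}\cdots g_{i_r}^{-1}g_{j_r}=1.
\end{equation}
Fix $r$ and let $m>r$. The exponent sum of $b$ in (\ref{count}) is
\[
\sum_km^k\big(|\{s\colon j_s\geq k\}|-|\{s\colon i_s\geq k\}|\big).
\]
Each coefficient has modulus less than $m$, so all of them vanish. Thus $(j_s)$ is a rearrangement of $(i_s)$. It follows that only $O(m^{r-1})$ solutions have two of the $i_s$ within distance one of each other.

In the remaining solutions, list the $i_s$ as $k_1<\cdots<k_r$ and set $X_s=g_{k_s}^{-1}g_{k_{s+1}}$. Each $X_s$ contains at least two letters $c$, and all powers of $b$ occurring in these words are distinct. In a reduced product of the $X_s^{\pm1}$, only the first letter $c$ of each $X_s$ can cancel. So the $X_s$ are free generators of a free group. Therefore (\ref{count}) holds exactly when the pairing of equal indices is non-crossing. We conclude that $m^{-r}\tau((L^*L)^r)$ tends to the $r$th Catalan number. Hence the law of $L^*L/m$ converges weakly to the free Poisson law of rate one, which has no atoms.

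For $K,\eta>0$, comparing dimensions of spectral subspaces in the group von Neumann algebra gives
\[
\tau\big(1_{[0,K]}(|D(w)|)\big)\leq\tau\big(1_{[0,\eta]}(|1-c|)\big)+\tau\big(1_{[0,K/\eta]}(|L|)\big).
\]
Take $K>1/\epsilon$, then $\eta$ small, and then $m$ large, so that the right-hand side is less than $\epsilon^2$. Inverting $D(w)$ on the spectral subspace $|D(w)|>K$ gives an element $\kappa$ of the group von Neumann algebra satisfying both inequalities. Take the real parts of its Fourier coefficients and truncate.
\end{proof}

\begin{prop}\label{swap}
For every finite set $X\subset M$ and $\epsilon>0$ there are a standard semicircular element $z\in M$ and a trace-preserving automorphism $\alpha$ of $M*C^*(S)$ such that $\|\alpha(z)-S\|<\epsilon$ and $\|\alpha(x)-x\|<\epsilon$ for all $x\in X$.
\end{prop}
\begin{proof}
We may assume $X\subset\Pol$. Let $\sigma$ be the semicircle law and let $\eta>0$. Choose a real polynomial $k(s,t)=-k(t,s)$ such that for $|s|\leq2$,
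\begin{equation}\label{kernel}
\int|(s-t)k(s,t)-1|^2\,d\sigma(t)<\eta^2,\qquad \Big|2\int k(s,t)\,d\sigma(t)-s\Big|<\eta.
\end{equation}
To obtain $k$, approximate $(s-t)/((s-t)^2+r^2)$ uniformly for a small $r>0$. This works because $\sigma$ has a bounded density, and its Cauchy transform extends continuously to $[-2,2]$ with real part $s/2$.

Fix a standard semicircular element $h\in eBe$. For $w\in F$ and $\kappa\in\R F$, put
\[
\rho=D(w)\kappa,\qquad z=whw^{-1},\qquad \zeta=ik(z\otimes1,1\otimes z),\qquad \partial=\partial_\kappa^\zeta=\partial_0^{\hat\kappa\#\zeta}.
\]
Then $\zeta=\zeta^\dagger$, so $\partial$ is real. By Lemma \ref{zero} and (\ref{conjugate}) it has a conjugate variable $J$. By (\ref{on_group}), every polynomial $f$ satisfies
\[
\partial_\kappa f(z)=i\big(\hat\rho f(z)-f(z)\hat\rho\big).
\]

Suppose we replace $\rho$ by $1$ in this formula. Then $\partial z$ becomes the function $(s-t)k(s,t)$ of $s=z\otimes1$ and $t=1\otimes z$. The contribution (\ref{conjugate}) of a tensor $f(z)\otimes f'(z)$ becomes $i\tau(f(z))f'(z)-i\tau(f'(z))f(z)$, so $J$ becomes $2\int k(z,t)\,d\sigma(t)$. Lemma \ref{norms} bounds the errors made in this replacement. Together with (\ref{kernel}) it gives
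\[
\|\partial z-1\otimes1\|_*\leq\eta+C\|\rho-1\|_2,\qquad \|J-z\|\leq\eta+C\|\rho-1\|_2,\qquad \|\hat\kappa\#\zeta\|_*\leq C\|\kappa\|_2,
\]
where $C$ depends only on $k$. By Lemma \ref{long_word} we can choose $w$ and $\kappa$ so that all three quantities are less than $2\eta$.

Let $\Theta$ and $\alpha_t$ be as in Lemma \ref{flow}(2). Then $\|\Theta z-S\|\leq8\eta$ and $\|\Theta S+z\|\leq2\eta$. Consequently the derivative of $e^{it}\alpha_t(z+iS)$ has norm at most $10\eta$. Integrating to $t=\pi/2$ yields
\[
\|\alpha_{\pi/2}(z+iS)+i(z+iS)\|\leq5\pi\eta,
\]
and taking real parts gives $\|\alpha_{\pi/2}(z)-S\|\leq5\pi\eta$.

For $x\in X$ we have $\Theta x=\partial_0x\#(\hat\kappa\#\zeta\#S)$. Its norm is at most $C_x\eta$, with $C_x$ depending only on $x$. Hence $\|\alpha_{\pi/2}(x)-x\|\leq\pi C_x\eta/2$. Take $\eta$ small.
\end{proof}

\begin{thm}\label{absorption}
The inclusion $M\subset M*\Sc$ is a point-norm limit of trace-preserving isomorphisms from $M$ onto $M*\Sc$.
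\end{thm}
\begin{proof}
Fix a finite set $X\subset M$. Apply Proposition \ref{swap} to $S_1,\ldots,S_n$ in turn, obtaining $z_j$ and $\alpha_j$. We require $\alpha_j$ to nearly fix $X\cup\{z_1,\ldots,z_{j-1}\}$, and we extend it by the identity on the other semicircular generators. Then $\beta=\alpha_1\cdots\alpha_n$ nearly fixes $X$, and $\beta(z_j)$ is close to $S_j$ for $j\leq n$. Polynomials in $M$ and the $S_j$ are dense, and $\|z_j\|=2$. It follows that for any finite sets $X\subset M$ and $Y\subset M*\Sc$, some trace-preserving automorphism $\beta$ nearly fixes $X$ while $\beta(M)$ nearly contains $Y$.

Let $(x_j)$ and $(y_j)$ be dense sequences in $M$ and $M*\Sc$, and let $0<\epsilon<1$. We can now choose $\theta_n=\beta_1\cdots\beta_n$ and $z_{n,j}\in M$ inductively so that:
\begin{itemize}
\item $\|\theta_n(z_{n,j})-y_j\|<2^{-n}$ for $j\leq n$;
\item $\beta_n$ moves the elements of $X$, the $x_j$ with $j\leq n$, and the $z_{k,j}$ with $j\leq k<n$ by less than $2^{-n}\epsilon$.
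\end{itemize}
The restrictions $\theta_n|_M$ converge to a trace-preserving $*$-homomorphism $\theta$, which is within $\epsilon$ of the inclusion on $X$. Since $\|\theta(z_{n,j})-y_j\|\leq2^{1-n}$, it is onto.
\end{proof}

\section{Isomorphisms}

\subsection{Saturated algebras}

Let $B$ be a tracial algebra. Choose countably many projections $e_n$ over $B$ such that every projection over $B$ is subequivalent to a multiple of some $e_n$. For instance, one may take an approximate unit, or a single full projection. The \emph{saturation} $B^\sharp$ is obtained by adjoining infinitely many semicircular loops at each $e_n$. An isomorphism is said to be \emph{over $B$} if it fixes $B$.

\begin{lem}\label{swindle}
For any countable family $(y_j)$ of Gaussian or isometric edges between projections over $B$, we have $B^\sharp\gen{(y_j)}\cong B^\sharp$ over $B$.
\end{lem}
\begin{proof}
By Lemma \ref{rules}(b), $k^2$ loops at $e_n$ amount to one loop at $e_n^{\oplus k}$. For suitable $n$ and $k$, parts (a)--(c) of that lemma turn this loop into a free family containing a copy of $y_j$. Divide the loops so that each $j$ receives infinitely many such groups. Then $B^\sharp$ is generated over $B$ by a free family containing infinitely many copies of each $y_j$. Adding one more copy of each does not change this description.
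\end{proof}

In particular $B^\sharp$ does not depend on the choice of the $e_n$. Saturation therefore respects Morita equivalence and commutes with adjoining edges. If $B$ is unital with $\tau(1)=1$, then $B^\sharp=B*\Sc$. In general the corners of $B^\sharp$ by an approximate unit of $B$ have this form. By Proposition \ref{sr1}, $B^\sharp$ is simple and has cancellation of projections.

\begin{lem}\label{K_0_class}
Let $u_j\colon P_j\to Q_j$ and $u_j'\colon P_j'\to Q_j'$ be countable families of unitary edges between projections over $B$. If $[Q_j]-[P_j]=[Q_j']-[P_j']$ in $K_0(B)$ for all $j$, then $B^\sharp\gen{(u_j)}\cong B^\sharp\gen{(u_j')}$ over $B$.
\end{lem}
\begin{proof}
First suppose $P_j'=P_j\oplus R_j$ and $Q_j'=Q_j\oplus R_j$. Reveal the isometric edges $v_j=u_j'R_j$. What remains is a free family of unitary edges $P_j\to Q_j'-v_jv_j^*$ over $B^\sharp\gen{(v_j)}$. By cancellation in this algebra, $Q_j'-v_jv_j^*$ is equivalent to $Q_j$. Thus Lemma \ref{rules}(a) gives
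\[
B^\sharp\gen{(u_j')}\cong B^\sharp\gen{(v_j)}\gen{(u_j)},
\]
and Lemma \ref{swindle} removes the $v_j$.

In general, choose $R_j$ such that $P_j\oplus Q_j'\oplus R_j$ and $P_j'\oplus Q_j\oplus R_j$ are equivalent. By the first case we may add $Q_j'\oplus R_j$ to both ends of $u_j$, and $Q_j\oplus R_j$ to both ends of $u_j'$. The two families then have equivalent ends, and Lemma \ref{rules}(a) applies.
\end{proof}

\begin{prop}\label{stable}
Let $\Gamma,\Gamma'$ be weighted graphs such that $\ker d$ and $\ker d'$ have the same rank. Every trace-preserving isomorphism $\varphi\colon K_0(\A(\Gamma))\to K_0(\A(\Gamma'))$ is induced by a Morita equivalence $\A(\Gamma)^\sharp\sim\A(\Gamma')^\sharp$.
\end{prop}
\begin{proof}
By Proposition \ref{K-theory}, saturation does not change $K$-theory. By Lemma \ref{swindle} we may assume that all edges are unitary. The following two moves preserve the saturated algebra up to a Morita equivalence which respects the classes of the existing vertices.

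\emph{Move 1.} Add countably many vertices $r_j$ and edges $u_j\colon P_j\oplus r_j\to Q_j$, where $P_j$ and $Q_j$ are non-empty sums of existing vertices. Revealing $v_j=u_jP_j$ leaves edges which merely identify $r_j$ with $Q_j-v_jv_j^*$. So the new algebra has $\A(\Gamma)\gen{(v_j)}$ as a full corner, and Lemma \ref{swindle} applies.

\emph{Move 2.} Write $E=E^0\sqcup E^1$. Replace each $j\in E^1$ by any edge whose image under $d$ is congruent to $d(j)$ modulo $d(\Z E^0)$. This is Lemma \ref{K_0_class}, with $B$ the algebra of the graph with edge set $E^0$.

Identify the two $K_0$-groups by $\varphi$. For each $v'\in V'$ write $[v']=[Q]-[P]$ with $P,Q$ non-empty sums from $V$. Using Move 1, add $v'$ and an edge $P\oplus v'\to Q$ to $\Gamma$. Add $V$ to $\Gamma'$ in the same way. We obtain graphs $\Gamma_1,\Gamma_2$ on the same weighted set $W=V\sqcup V'$.

Their maps $d_1,d_2$ have the same image, namely the kernel of $\Z W\to K_0$. This image is free abelian, so both maps split onto it. Their kernels are isomorphic to $\ker d$ and $\ker d'$. Hence the two edge sets can be identified with a single set $E_*$, and $d_2=d_1T$ for an automorphism $T$ of $\Z E_*$.

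By Move 1, add to both graphs the same new vertices and edges, indexed by $E_*\times\N$. The two maps now differ by composition with
\[
T\oplus1\oplus1\oplus\cdots=(T\oplus T^{-1}\oplus T\oplus T^{-1}\oplus\cdots)(1\oplus T\oplus T^{-1}\oplus T\oplus\cdots).
\]
By Whitehead's identity, $T\oplus T^{-1}$ is a product of six unitriangular $2\times2$ block matrices. So each factor on the right is a product of six block unitriangular matrices for the partition of the edges into even and odd levels. Composing with such a matrix is an instance of Move 2. Finitely many moves thus join $\Gamma$ to $\Gamma'$, and the resulting Morita equivalence induces $\varphi$.
\end{proof}

\subsection{Classification}

\begin{thm}\label{classification}
Let $A$ and $A'$ be simple, non-nuclear, freely presented $C^*$-algebras. Then they have unique tracial states $\tau$ and $\tau'$, and $A\cong A'$ if and only if
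\[
\big(K_0(A),[1],\tau_*,K_1(A)\big)\cong\big(K_0(A'),[1],\tau'_*,K_1(A')\big).
\]
Moreover, $A\cong A*\Sc$.
\end{thm}
\begin{proof}
Let $A$ be a full corner of $\A(\Gamma)$. Then $\A(\Gamma)$ is simple and non-nuclear. By Proposition \ref{good_edge}, $\A(\Gamma)\sim B\gen{u}$ with $u\colon e'\to e$ a unitary edge between diffuse projections. Replacing $B$ by its corner at $e\oplus e'$ and rescaling the trace, we are in the setting of Section \ref{transport}. By simplicity $\A(\Gamma)\sim M$. Theorem \ref{absorption} gives $M\cong M^\sharp$, and hence
\[
\A(\Gamma)\sim M\cong M^\sharp\sim\A(\Gamma)^\sharp.
\]
In particular $A$ is Morita equivalent to $M*\Sc$, so it has a unique tracial state by Proposition \ref{sr1}. The invariant is therefore preserved by isomorphisms.

We also see that $A\cong p\A(\Gamma)^\sharp p$ for a projection $p$ over $\A(\Gamma)^\sharp$. Likewise $A'\cong p'\A(\Gamma')^\sharp p'$. Scale the weights so that $p$ and $p'$ have trace one, and suppose the invariants agree. By Propositions \ref{K-theory} and \ref{stable}, there is a Morita equivalence $\A(\Gamma)^\sharp\sim\A(\Gamma')^\sharp$ carrying $[p]$ to $[p']$. By cancellation it carries $p$ to a projection equivalent to $p'$. Thus $A\cong A'$.

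Finally, $A*\Sc$ is a full corner of $\A(\Gamma)^\sharp$ and has the same invariant as $A$. So the same argument gives $A\cong A*\Sc$.
\end{proof}

\begin{rem}
If the graph is finite, it is enough to assume that $A$ is simple and infinite dimensional. Such an algebra is not of type I. Proposition \ref{good_edge} then places two free Haar unitaries in a corner of a matrix algebra over $A$, and so $A$ is not nuclear.
\end{rem}

By Example \ref{graph_of_algebras}, the theorem applies to every finitely generated virtually free group which is not virtually cyclic and has no non-trivial finite normal subgroup, since these groups are $C^*$-simple \cite{dlH07}. Proposition \ref{K-theory} computes the invariant from the restriction maps between representation rings of the finite vertex and edge groups. For free products the answer is especially simple.

\begin{cor}\label{groups}
Let $G=G_1*\cdots*G_n$ be a free product of $n\geq2$ non-trivial finite groups, other than $\Z/2*\Z/2$. Let $k(G_i)$ be the number of conjugacy classes of $G_i$. The two integers
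\[
r=\sum_i\big(k(G_i)-1\big),\qquad l=\operatorname{lcm}(|G_1|,\ldots,|G_n|)
\]
form a complete isomorphism invariant for the algebras $C^*_r(G)$. In particular, $C^*_r(\Z/2*\Z/3)\cong C^*_r(\Z/2*S_3)$.
\end{cor}
\begin{proof}
We have $K_1=0$, and $K_0$ is the sum of the representation groups of the $G_i$ with the regular representations identified. Each regular representation contains the trivial one exactly once. Hence $K_0\cong\Z^{r+1}$ and $[1]$ is primitive. The range of $\tau_*$ is $\frac1l\Z$, so $r$ and $l$ are invariants.

Conversely, write $K_0=\Z\oplus\Z^r$ with $l\tau_*$ the first coordinate. Then $[1]=(l,x)$ with $x$ unimodular modulo $l$. Trace-preserving automorphisms can add any element of $l\Z^r$ to $x$, and can act on $x$ by $SL_r(\Z)$. Since $r\geq2$, they act transitively on all such $x$. Both groups in the last statement have $(r,l)=(3,6)$.
\end{proof}

\begin{cor}
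If $m,n\geq2$ are coprime, then $M_m(\C)*M_n(\C)\cong M_{mn}(\Sc)$.
\end{cor}
\begin{proof}
Both algebras are simple \cite{A82}, non-nuclear, and freely presented. Both have $K_1=0$ and $K_0=\Z$ with $[1]=mn$.
\end{proof}

\begin{cor}
Let $\mathcal{P},\mathcal{P}'$ be subfactor planar algebras with loop parameters greater than one, whose principal graphs have weighted vertex sets $(V,\mu)$ and $(V',\mu')$. Then $A(\mathcal{P})\cong A(\mathcal{P}')$ if and only if some isomorphism $\Z V\to\Z V'$ preserves $\star$ and the weights. In finite depth, this holds if and only if $|V|=|V'|$ and $\mu(\Z V)=\mu'(\Z V')$.
\end{cor}
\begin{proof}
The first statement follows from Example \ref{GJS}, Proposition \ref{K-theory}, and Theorem \ref{classification}. In finite depth the weights are algebraic integers, so $1$ is primitive in the free abelian group $\mu(\Z V)$. The surjection $\Z V\to\mu(\Z V)$ therefore has a splitting which sends $1$ to $\star$. Its kernel is free, of rank determined by $|V|$ and $\mu(\Z V)$.
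\end{proof}

\begin{rem}
For the Temperley--Lieb planar algebra with $\delta\geq2$, the invariant is $\Z[x]$ with unit $1$ and evaluation at $\delta$. The substitution $x\mapsto x-1$ shows that the parameters $\delta$ and $\delta+1$ give isomorphic $C^*$-algebras. So $A(\mathcal{P})$ does not remember the index.
\end{rem}

\subsection{Free groups are not $C^*$-superrigid}

We now use the flows of Lemma \ref{flow}(1). Call a unitary \emph{special} if it is a finite product of exponentials $e^{ia}$ with $a=a^*$ of trace zero.

\begin{lem}\label{translate}
Let $M$, $F$, and $D$ be as in Section \ref{transport}, and let $g\in F$ satisfy $D(g)\neq0$. Let $v$ be a special unitary in a unital $C^*$-algebra $N$ with a faithful tracial state. For every $\epsilon>0$ there is a trace-preserving automorphism $\gamma$ of $M*N$ which fixes $eBe$ and $N$ and satisfies $\|\gamma(g)-vg\|<\epsilon$.
\end{lem}
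\begin{proof}
By composing automorphisms we may assume $v=e^{ia}$. Linnell's theorem \cite{L93} states that every non-zero element of $\C F$ is injective on $\ell^2F$. Applied to $D(g)^*$, it shows that $\|D(g)\kappa-1\|_2$ can be made arbitrarily small with $\kappa\in\R F$.

By Lemma \ref{zero}, we may apply Lemma \ref{flow}(1) to $\partial_\kappa$ and $a$. The resulting flow fixes $eBe$ and $N$. By (\ref{on_group}) and Lemma \ref{norms},
\[
\Big\|\frac{d}{dt}\,e^{-ita}\alpha_t(g)\Big\|=\|\Theta g-iag\|\leq2\|a\|\,\|D(g)\kappa-1\|_2.
\]
Take $\gamma=\alpha_1$.
\end{proof}

\begin{thm}\label{superrigid}
Let $\phi$ be the endomorphism of $\F_2=\gen{x,y}$ given by $\phi(x)=x$ and $\phi(y)=y^2xy^{-1}x^{-1}$. Let $G$ be the direct limit of $\F_2\xrightarrow{\phi}\F_2\xrightarrow{\phi}\cdots$. Then $G$ is locally free and not free, and $C^*_r(G)\cong C^*_r(\F_2)$.
\end{thm}
\begin{proof}
Put $w=\phi(y)$. Since $x$ and $w$ do not commute, $\phi$ is injective. It is not surjective, because $\gen{x,y\mid w}$ is the non-abelian Baumslag--Solitar group $BS(1,2)$. So $G$ is locally free and not finitely generated. As $\phi$ induces the identity on the abelianization, $G$ has abelianization $\Z^2$. Hence $G$ is not free.

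Let $A=C^*_r(\F_2)$. We claim that $\phi\colon A\to A$ is a point-norm limit of automorphisms. Below, $\approx$ denotes an error in norm which can be made arbitrarily small. Choose a Haar unitary $z=e^{if(S_1)}\in\Sc$, with $f$ continuous and $f(S_1)$ uniformly distributed on $[-\pi,\pi]$. It is special. We construct three automorphisms of $A*\Sc$.

First apply Lemma \ref{translate} with $M=C^*(x)*C^*(y)$, $b=x$, $c=y$, and $N=\Sc$. Here $D(w)=(1+y-y^2xy^{-1})(1-y)\neq0$. We obtain $\gamma_1$ fixing $x$, with $\gamma_1(w)\approx zw$.

Next, $wy^{-1}$ lies in the commutator subgroup of $\F_2$, so its $K_1$-class is trivial. By Proposition \ref{sr1} it is a product of exponentials in $A$. Hence $\lambda wy^{-1}$ is special for some scalar $\lambda$ of modulus one. Apply Lemma \ref{translate} with $M=C^*(S_2,S_3,\ldots)*C^*(S_1)$, $c=z$, $g=z^{-1}$, and $N=A$. We obtain $\gamma_2$ fixing $A$, with $\gamma_2(z)\approx\bar\lambda zyw^{-1}$.

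Finally, $y$ is a Haar unitary free from $C^*(x,\Sc)$. So there is an automorphism $\gamma_3$ fixing $x$ and $\Sc$, with $\gamma_3(y)=\lambda z^{-1}y$. The composition $\gamma=\gamma_3\gamma_2\gamma_1$ fixes $x$, and
\[
\gamma(w)\approx\gamma_3\gamma_2(zw)\approx\gamma_3(\bar\lambda zy)=y.
\]
By Theorem \ref{absorption} there is an isomorphism $\theta\colon A\to A*\Sc$ with $\theta(x)\approx x$ and $\theta(y)\approx y$. The automorphism $\theta^{-1}\gamma^{-1}\theta$ of $A$ then sends $x$ close to $x$ and $y$ close to $w$. This proves the claim.

Let $(a_j)$ be dense in $A$. Inductively choose increasing finite sets $X_n\subset A$ and automorphisms $\beta_n$ such that
\[
X_n\supset\{a_1,\ldots,a_n\}\cup\phi(X_{n-1})\cup\beta_{n-1}(X_{n-1}),\qquad \|\beta_n(a)-\phi(a)\|<2^{-n}\quad(a\in X_n).
\]
We also include in $X_n$ the images of $a_1,\ldots,a_n$ from all earlier stages of both systems $(A,\phi)$ and $(A,\beta_n)$. The identity maps then form an approximate intertwining of these systems, so their limits are isomorphic by Elliott's theorem \cite[Section 2.3]{R02}. The first limit is $C^*_r(G)$, and the second is $A$.
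\end{proof}

\begin{cor}
No free group $\F_n$ with $2\leq n\leq\infty$ is $C^*$-superrigid. In particular, there are non-isomorphic torsion-free groups with isomorphic reduced $C^*$-algebras.
\end{cor}
\begin{proof}
The isomorphism in Theorem \ref{superrigid} preserves the unique trace, so $C^*_r(G*\F_{n-2})\cong C^*_r(\F_n)$. The group $G*\F_{n-2}$ is torsion-free. It is not free because it contains $G$.
\end{proof}

\end{document}
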